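\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Kc}{\mathcal K}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\Frac}{Frac}

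\title{Fibrations of Fano hypersurfaces with fibers of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar showed that very general Fano hypersurfaces whose degree is large compared to their dimension are not birational to conic bundles. We prove that on a very general complex hypersurface of degree $d$ and any dimension $n\ge3$, every rational fibration with fibers of dimension at most $d/2-O(\sqrt d)$ has fibers of general type. The same holds up to fiber dimension $d-\sqrt{2n}-O(\sqrt d)$, which is asymptotically sharp for Fano hypersurfaces with $n=o(d^2)$. In particular, for $d\ge 12$ there is no fibration in genus one curves, K3 surfaces or abelian surfaces. We degenerate to a variety in characteristic $p$ that has an inseparable cover with negative ramification, and we return to characteristic zero by comparing the second terms of Hilbert functions.
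\end{abstract}

\maketitle

\section{Introduction}

This paper asks which varieties can occur as the fibers of a rational fibration $X\dra B$ of a complex hypersurface $X\subset\PP^{n+1}$ of degree $d$. Linear projections give fibrations in $k$-dimensional hypersurfaces of degree $d$. These fibers are of general type for $k\le d-3$, Calabi--Yau for $k=d-2$, and Fano for larger $k$. If $X$ is of general type, then so are the fibers of all its fibrations. If $X$ is Fano, its canonical class no longer forces this, and one would like to know whether a nonlinear fibration can have rational, abelian or Calabi--Yau fibers of much smaller dimension than the linear ones.

We show that on a very general hypersurface it cannot, however large $n$ is. Throughout, we put
\[
\mu=\mu(n,d):=\max\Big\{\frac d2-1,\ \ d-\sqrt{2n}-3\Big\},
\]
and we write $\vol(F)$ for the volume of the canonical divisor on a smooth projective model of $F$.

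\begin{Lthm}\label{thm:A}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$ and dimension $n\ge3$, and let $p\le\mu$ be a prime. If $X\dra B$ is a rational fibration whose general fiber $F$ has dimension $1\le k\le p-3$, then $F$ is of general type, and
\[
\vol(F)\ge (p-k-2)^k .
\]
For example, if $d\ge12$, then every fibration of $X$ in curves or surfaces has fibers of general type.
\end{Lthm}

The table lists degrees beyond which all fibers of dimension $k$ are of general type. They do not depend on $n$.
\begin{center}
\setlength{\tabcolsep}{10pt}\def\arraystretch{1.25}
\begin{tabular}{c|cccccc}
$k\le$ & 2 & 4 & 8 & 10 & 14 & 16\\ \hline
$p$ & 5 & 7 & 11 & 13 & 17 & 19\\ \hline
$d\ge$ & 12 & 16 & 24 & 28 & 36 & 40
\end{tabular}
\end{center}

Let $k_0(X)$ be the least $k\ge1$ such that $X$ has a rational fibration with $k$-dimensional fibers that are not of general type. Our bounds determine the order of magnitude of this invariant.

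\begin{Lthm}[Follows from Corollary~\ref{cor:explicit}]\label{thm:B}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of dimension $n\ge 3$ and degree $3\le d\le n+2$. Then
\[
\mu-3\sqrt\mu\ <\ k_0(X)\ \le\ d-2 .
\]
Thus, as $d\to\infty$, we have $k_0(X)\ge(\frac12-o(1))d$ uniformly in $n$, and $k_0(X)=(1-o(1))d$ if $n=o(d^2)$.
\end{Lthm}

Theorem~\ref{thm:A} also holds for every cover of $X$ of degree prime to $p$. This constrains arbitrary covering families of varieties that are not of general type (Corollary~\ref{cor:covering}).

\subsection{Relation to earlier work}
In small Fano index, fibrations have been studied through birational rigidity. Smooth hypersurfaces of index one have no fibration in rationally connected varieties over a base of positive dimension \cite{dF}, and Cheltsov \cite{Che} described the fibrations of Kodaira dimension zero on general ones. Pukhlikov \cite{Puk} classified the rationally connected fibrations of general hypersurfaces of index two and large dimension. He conjectured that, for $d$ larger than about $n/2$, rationally connected fibers have dimension at least $d-1$. In that range Theorem~\ref{thm:B} gives $d-O(\sqrt d)$ for very general $X$, and it does so for all fibers that are not of general type.

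For curve fibrations in higher index, the known results come from characteristic $p$. Koll\'ar \cite{Kol} excluded conic bundles for $d\ge3\lceil (n+3)/4\rceil$. Building on work of Chen and Stapleton \cite{CS}, Fiammengo \cite{Fia} improved this to $d\ge 3\lceil (n+2)/4\rceil$. Chen, Church, Ji and Stapleton \cite{CCJS} excluded genus one fibrations for $d\ge5\lceil (n+3)/6\rceil$, and higher genera in narrower ranges. They combined Koll\'ar's method with the specialization of the genus of the fibers and with Tate's genus change formula \cite{Tate}. All of these results need $d$ to grow linearly with $n$. We know of no earlier result that excludes fibrations in K3 or abelian surfaces of arbitrary polarization on hypersurfaces of high index.

Hotchkiss \cite{Hot} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} recently proved that very general hypersurfaces of degree at least $4$ are stably irrational in every dimension. Stable irrationality does not restrict the type of the fibers, since conic bundles can be stably irrational. As in \cite{BBPZ}, we use a limit that is singular along a large subvariety, and we rescale the normal directions. Diagonal equations of the resulting shape also appear in Schreieder's work \cite{Sch}, with exponent prime to the characteristic.

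We do not determine $k_0(X)$ exactly, and for $n\gg d^2$ our bounds differ by a factor of two.

\begin{question}
Is $k_0(X)\ge d-3$ for every very general Fano hypersurface of degree $d$?
\end{question}

For large $n$ one cannot ask for more, because projection from a linear space contained in $X$ has fibers of degree $d-1$.

\subsection{Plan of the proof}
Both theorems follow from Theorem~\ref{thm:main}, whose proof has three steps. The overall plan is that of \cite{CCJS}: specialize the fibration to characteristic $p$ and bound its fibers from below there. Two difficulties are new. The specialized fibers need not be geometrically reduced, and there is no genus bound with which to prevent this. Moreover, pluricanonical forms on them need not lift to characteristic zero.

We therefore measure the canonical class by the second term of a Hilbert function. In \S\ref{sec:can} we prove a Riemann--Hurwitz inequality and a universal lower bound for this quantity, with no separability assumption. In \S\ref{sec:deg} we show that lower bounds for it pass from a residue field to the generic fiber. In \S\ref{sec:hyp} we degenerate $X$ to a variety $W$ with a purely inseparable cover of very negative ramification. The Riemann--Hurwitz inequality for this cover then gives the required positivity for all fibrations of $W$ at once. The explicit bounds are derived in \S\ref{sec:explicit}.

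\section{Background}

A \emph{rational fibration} is a dominant rational map of varieties whose generic fiber is geometrically integral, of dimension $k\ge1$. In characteristic zero we always replace fibers by smooth projective models. Over $\CC$, the general fiber and the generic fiber have the same canonical volume \cite{Siu}, and we work with the latter. For us a complex hypersurface is \emph{very general} if it has an equation whose coefficients are algebraically independent over $\QQ$.

Let $D$ and $M$ be nef Cartier divisors on a $k$-dimensional projective variety over any field. Then $h^0(tM)=M^kt^k/k!+o(t^k)$, and the Khovanskii--Teissier inequality
\begin{equation}\label{eq:KT}
D\cdot M^{k-1}\ge (D^k)^{1/k}(M^k)^{(k-1)/k}
\end{equation}
holds; see \cite[\S1.4, \S1.6]{Laz}. We also use Khovanskii's theorem \cite{Kho}: if the differences of a finite set $\Sigma\subset\ZZ^k$ generate $\ZZ^k$, then the $l$-fold sumset $l\Sigma$ has $l^k\vol(\operatorname{conv}\Sigma)+o(l^k)$ elements.

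\begin{lemma}\label{lem:zariski}
Let $F$ be a smooth projective geometrically integral variety of dimension $k$ over a field of characteristic zero. Let $H$ be an ample $\QQ$-divisor such that $K_F+H$ is big. Then there are a smooth projective birational model $\sigma\colon F'\to F$ and a nef $\QQ$-divisor $P$ on $F'$ with
\[
\vol(K_F+H)=P^k=(K_{F'}+\sigma^*H)\cdot P^{k-1}.
\]
\end{lemma}

\begin{proof}
The section ring of $K_F+H$ is finitely generated by \cite[Corollary 1.1.2]{BCHM}; this can be checked over the algebraic closure. Resolve the base ideal of a sufficiently divisible multiple. We obtain $K_{F'}+\sigma^*H\sim_\QQ P+E$, where $P$ is nef and big, $E$ is effective, and $\vol(P)=\vol(P+E)=\vol(K_F+H)$. Hence $\vol(P+sE)$ is constant for $0\le s\le1$. Its derivative at $s=0$ is $kP^{k-1}\cdot E$ by \cite[Theorem A]{BFJ}, so $P^{k-1}\cdot E=0$.
\end{proof}

\subsection{Divisors and lattices on a function field}
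Let $L/K$ be a finitely generated field extension of transcendence degree $k\ge1$. It need not be separable, and $K$ need not be algebraically closed in $L$. Dimensions and intersection numbers are taken over $K$.

A \emph{model} is a normal projective $K$-variety with function field $L$. A \emph{divisor} is a $\QQ$-Cartier $\QQ$-divisor on a model, identified with its pullbacks to higher models. The space $H^0(D)=\{f\in L^\times:\operatorname{div}f+D\ge0\}\cup\{0\}$ does not depend on the model.

A \emph{lattice} in a finite-dimensional $L$-vector space $E$ is a locally free subsheaf of full rank of the constant sheaf $E$ on a model, again identified with its pullbacks. Every coherent subsheaf that spans $E$ \emph{generates} a lattice, because its pullback modulo torsion is locally free on a suitable normalized blow-up. For a lattice $\Ec$ and a divisor $D$, we let $H^0(\Ec(D))\subset E$ be the space of sections of $\Ec\otimes\Oc(\lfloor D\rfloor)$ on any model carrying both.

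\begin{definition}\label{def:pol}
A \emph{polarization} of $L/K$ is a sequence $0\le M_1\le M_2\le\cdots$ of big semiample divisors whose \emph{volume} $V:=\sup_j M_j^k$ is finite. For a divisor $D$, a lattice $\Ec$ and an integer $t\ge0$, put
\[
\deg D:=\lim_{j\to\infty}D\cdot M_j^{k-1},\qquad \deg\Ec:=\deg(\det\Ec),\qquad H^0(\Ec,t):=\bigcup_jH^0(\Ec(tM_j)).
\]
We write $H^0(D,t)$ when $\Ec=\Oc(D)$ and $H^0(t)$ when $\Ec=\Oc$, and we write $h^0$ for dimensions. The \emph{canonical degree} of the polarized field $L$ is
\[
\can(L):=\liminf_{t\to\infty}\ \frac{2\,(k-1)!}{t^{k-1}}\Big(\frac{V t^k}{k!}-h^0(t)\Big)\ \in[-\infty,\infty].
\]
\end{definition}

The limit defining $\deg D$ exists. For nef $D$ the sequence increases, and it is bounded by $cV$ as soon as $cM_1-D$ is $\QQ$-linearly equivalent to an effective divisor. Every divisor is a difference of nef ones. The function $\deg$ is linear, respects linear equivalence, and is nonnegative on effective divisors. By \eqref{eq:KT},
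\begin{equation}\label{eq:KT2}
\deg D\ge V^{(k-1)/k}\qquad\text{for every nef and big Cartier divisor }D.
\end{equation}

\begin{example}
If every $M_j$ equals an effective ample Cartier divisor $A$ on a smooth model $S$, then Riemann--Roch gives $\can(L)=K_S\cdot A^{k-1}$. The polarizations that arise from degenerations need not live on a single model.
\end{example}

\section{The canonical degree of a polarized function field}\label{sec:can}

The aim of this section is to bound $\can(L)$ from below in characteristic $p$ (Proposition~\ref{prop:cover}). We fix a polarization of $L/K$ and abbreviate $\tau:=t^{k-1}/(k-1)!$.

The first lemma is a form of Fujita approximation. Its proof uses Newton--Okounkov bodies as in \cite{KK,LM}, and as in \cite{Cut} over nonclosed fields.

\begin{lemma}\label{lem:leading}
For every Cartier divisor $D$ we have $h^0(D,t)\le Vt^k/k!+o(t^k)$.
\end{lemma}

\begin{proof}
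Since $M_1$ is big, multiplication by a fixed function embeds $H^0(D,t)$ in $H^0(t+c)$ for some constant $c$. So we may assume $D=0$.

Choose a regular closed point on a model, with residue field $K_1$ of degree $f$ over $K$. A regular system of parameters defines a surjective valuation $\nu\colon L^\times\to\ZZ^k$ with residue field $K_1$. It filters every finite-dimensional subspace of $L$, with graded pieces of dimension at most $f$. Let $u_1,\dots,u_f\in L$ lift a basis of $K_1$. Let $\Delta$ be the convex hull of the points $\nu(s)/t$, for $t\ge1$ and $0\ne s\in H^0(t)$.

Let $\Delta'$ be the convex hull of finitely many of these points. Take $j$ large and then $t_0$ large and divisible, and put $\Sigma:=\nu(H^0(t_0M_j)\setminus0)$. The convex hull of $\Sigma$ contains $t_0\Delta'$. Since $M_j$ is big, we may arrange that any given finite subset of $L$ lies in $H^0(t_0M_j)$ after multiplication by a common nonzero function. So we may assume that the differences of $\Sigma$ generate $\ZZ^k$, and that $gu_1,\dots,gu_f\in H^0(t_0M_j)$ for some $g\ne0$. Then $H^0((l+1)t_0M_j)$ has a graded piece of dimension $f$ at each point of $l\Sigma+\nu(g)$. Letting $l\to\infty$ and applying Khovanskii's theorem, we get $f\vol(\Delta')\le M_j^k/k!$.

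Thus $f\vol(\Delta)\le V/k!$. The convex set $\Delta$ has nonempty interior and finite volume, so it is bounded. Therefore $h^0(t)\le f\cdot\#(t\Delta\cap\ZZ^k)\le Vt^k/k!+o(t^k)$.
\end{proof}

The next lemma plays the role of the differentiability of the volume \cite{BFJ,LM}.

\begin{lemma}\label{lem:variation}
For every lattice $\Ec$ of rank $\rho$ we have $h^0(\Ec,t)\ge\rho\, h^0(t)+(\deg\Ec)\,\tau-o(\tau)$.
\end{lemma}

\begin{proof}
Let $\Ec$ live on a model $S$, and let $M_j$ live on a model $S_j$ dominating $S$. Choose a very ample $H$ on $S$ such that $\Ec^\vee(H)$ is globally generated. Let $s$ be the generic section of $\Oc(H)$ and let $\varphi\colon\Ec\to\Oc(H)^{\rho}$ be the generic homomorphism. They are defined over a purely transcendental extension $K'$ of $K$. Base change to $K'$ preserves normality, integrality and all the numbers in the statement, so we work over $K'$.

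Put $T=\{s=0\}$ and $D=\{\det\varphi=0\}$. The pullback of $T$ or $D$ to $(S_j)_{K'}$ is a localization of an incidence scheme. This scheme is locally the product of $S_j$, an affine space and a generic determinantal hypersurface, so it is integral. Hence the pullback is a prime divisor (or is empty, in the case of $D$), and its generic point lies over the generic point of $S_j$. In particular it is not contained in any divisor defined over $K$, and the function fields $K'(T)$ and $K'(D)$ do not depend on $j$.

First consider restriction of $H^0(H,t)$ to the generic point of $T$. The kernel contains $sH^0(t)$. For each $j$, the image contains the restriction of $s_0H^0(tM_j)$, where $s_0\ne 0$ is a section of $\Oc(H)$ defined over $K$. A multiple of $M_j$ defines a birational morphism, which is an isomorphism at the generic point of $T$. The Hilbert polynomial of the image of $T$, together with $M_j\ge0$, shows that this restriction has dimension at least $(H\cdot M_j^{k-1})\tau-o(\tau)$. As $j$ is arbitrary,
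\begin{equation}\label{eq:lower}
h^0(H,t)\ge h^0(t)+(\deg H)\tau-o(\tau).
\end{equation}

If $D$ is empty, then $\Ec\cong\Oc(H)^\rho$ and we are done. Otherwise the cokernel $C$ of $\varphi$ at the generic point of $D$ is a line over $K'(D)$. At every other point of codimension one of $(S_j)_{K'}$, the map $\varphi$ is an isomorphism. So the sequence
\[
0\to H^0(\Ec,t)\to H^0(H,t)^\rho\to C
\]
is exact. We claim that the last map has rank at most $(\deg D)\tau+o(\tau)$. If $k=1$, this holds because $\dim_{K'}C=\deg D$. If $k\ge2$, the restrictions of the $M_j$ form a polarization of $K'(D)/K'$ of volume $\deg D$. The image of $\Oc(H)^\rho$ generates a lattice $\mathcal C$ in $C$, and the image of our map lies in $H^0(\mathcal C,t)$. The claim now follows from Lemma~\ref{lem:leading}.

Since $D\sim\rho H-\det\Ec$, the claim and \eqref{eq:lower} prove the lemma.
\end{proof}

If $L_1/L$ is a finite extension of degree $\rho$, we polarize $L_1/K$ by pulling back the $M_j$. This multiplies the volume, and the degrees of divisors, by $\rho$. We call a lattice in the $L$-vector space $L_1$ \emph{integral} if its local sections are integral over the structure sheaf.

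\begin{lemma}[Riemann--Hurwitz inequality]\label{lem:RH}
If $\Ec$ is an integral lattice in $L_1$, then
\[
\rho\can(L)\ge\can(L_1)+2\deg\Ec .
\]
\end{lemma}

\begin{proof}
By integrality, $H^0(\Ec,t)$ is contained in the space $H^0_{L_1}(t)$ attached to $L_1$. Lemma~\ref{lem:variation} therefore gives
\[
\frac{\rho Vt^k}{k!}-h^0_{L_1}(t)\le\rho\Big(\frac{Vt^k}{k!}-h^0(t)\Big)-(\deg\Ec)\tau+o(\tau).
\]
Multiply by $2/\tau$ and take lower limits.
\end{proof}

For the rest of this section, $K$ has characteristic $p>2$. We call a Cartier divisor $H$ \emph{separating} if $L$ is finite and separable over the subfield generated over $K$ by the ratios of elements of $H^0(H)$.

\begin{lemma}\label{lem:trivial}
If $H$ is separating, then $\can(L)\ge-(k+1)\deg H$.
\end{lemma}

\begin{proof}
Choose a finite purely inseparable extension $K_1/K$ such that the compositum $L_1=LK_1$ is separable over $K_1$. The lattice in $L_1$ generated by $K_1$ is integral. It is also globally generated, so its degree is nonnegative. By Lemma~\ref{lem:RH}, we get $[L_1:L]\can(L)\ge\can(L_1)$. (For curves, this is the drop of the genus under constant field extension studied in \cite{Tate}.) The divisor $H$ stays separating on $L_1$, and replacing $K$ by $K_1$ rescales $\can$ and $\deg$ by the same factor. So we may assume that $L/K$ is separable.

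Choose $x_0,\dots,x_k\in H^0(H)$ such that the $x_i/x_0$ form a separating transcendence basis. Let $q$ be a power of $p$. The fields $K$ and $L^q$ are linearly disjoint over $K^q$. The monomials $\prod_{i\ge1}(x_i/x_0)^{\alpha_i}$, for $\alpha\in\{0,\dots,q-1\}^k$, form a basis of $L$ over $KL^q$. Put $c(\alpha)=\lceil|\alpha|/q\rceil$. For $s\in H^0(-c(\alpha)H,t)$ we have
\[
s^q\,x_0^{qc(\alpha)-|\alpha|}x_1^{\alpha_1}\cdots x_k^{\alpha_k}\in H^0(qt).
\]
As $\alpha$ varies and $s$ runs through a basis, these elements are linearly independent over $K$. Hence $h^0(qt)\ge\sum_\alpha h^0(-c(\alpha)H,t)$.

Fix $t$, divide by $q^k$, and let $q\to\infty$. By Lemma~\ref{lem:leading},
\[
\frac{Vt^k}{k!}\ge\sum_{c=1}^k\lambda_c\,h^0(-cH,t),
\]
where $\lambda_c$ is the volume of the set of $y\in[0,1]^k$ with $\lceil\sum y_i\rceil=c$. We have $\sum\lambda_c=1$ and $\lambda_c=\lambda_{k+1-c}$, so $\sum c\lambda_c=(k+1)/2$. By Lemma~\ref{lem:variation}, the right side is at least $h^0(t)-\frac{k+1}2(\deg H)\tau-o(\tau)$.
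\end{proof}

We now apply the last two lemmas to a purely inseparable cover. The determinant computation below is the familiar one behind the canonical bundle formula for such covers; compare \cite{Eke}. We write $\Omega_L$ for the module of absolute differentials of $L$.

\begin{proposition}\label{prop:cover}
Let $L^p\subset L'\subset L$ be a subfield such that $E:=L\cdot dL'\subset\Omega_L$ has finite dimension $s\ge1$, and put $L_1:=(L')^{1/p}\supset L$. Let $\Lc$ be a lattice in $\bigwedge^sE$ on a model $S$. Suppose that at each point $x\in S$, the stalk $\Lc_x$ is generated by $dy_1\wedge\dots\wedge dy_s$ for some $y_i\in L'\cap\Oc_{S,x}$. If $H$ is a Cartier divisor on $S$ that becomes separating on $L_1$, then
\[
\can(L)\ge\frac{p-1}{p}\deg\Lc-(k+1)\deg H .
\]
\end{proposition}

\begin{proof}
We have $[L_1:L]=[L':L^p]=p^s$. A tuple $y=(y_1,\dots,y_s)$ in $L'$ is a $p$-basis of $L'/L^p$ exactly when $dy_1\wedge\dots\wedge dy_s\ne0$. In that case the monomials $y^{\alpha/p}$, for $\alpha\in\{0,\dots,p-1\}^s$, form a basis of $L_1/L$. Put $b=p^{s-1}(p-1)/2$. We claim that the isomorphism of $L$-lines
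\begin{equation}\label{eq:det}
\Big({\bigwedge}^sE\Big)^{\otimes b}\longrightarrow\det L_1,\qquad (dy_1\wedge\dots\wedge dy_s)^{\otimes b}\longmapsto\bigwedge_\alpha y^{\alpha/p},
\end{equation}
does not depend on $y$.

Let $z$ be another $p$-basis. Write $dy=J\,dz$ with $J\in\mathrm{GL}_s(L')$, and write $y^\alpha=\sum_\beta c_{\alpha\beta}^pz^\beta$ with $c_{\alpha\beta}\in L$. In the $L'$-algebra $L'\otimes_{L^p}L'$, put $\eta_i=1\otimes y_i-y_i\otimes1$ and $\zeta_i=1\otimes z_i-z_i\otimes1$. This algebra is $L'[\zeta]/(\zeta_1^p,\dots,\zeta_s^p)$, and $\eta\equiv J\zeta$ modulo terms of degree at least two. The bases $(1\otimes y^\alpha)$ and $(\eta^\alpha)$ differ by a unitriangular matrix, and the same holds for $z$ and $\zeta$. So $\det(c_{\alpha\beta})^p$ is the determinant of $J$ acting on the truncated polynomial algebra. This determinant is a character of $\mathrm{GL}_s$, hence a power of $\det J$. Testing on scalar matrices shows that the exponent is $\frac1s\sum_\alpha|\alpha|=pb$. Thus $\det(c_{\alpha\beta})=(\det J)^b$, which proves the claim.

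Let $\Ec$ be the lattice in $L_1$ generated by the integral closure of $\Oc_S$. It is integral, and over a neighborhood of $x$ it contains the $y^{\alpha/p}$ attached to $x$. Hence \eqref{eq:det} maps $\Lc^{\otimes b}$ into $\det\Ec$, and $\deg\Ec\ge b\deg\Lc$. By Lemma~\ref{lem:RH}, and by Lemma~\ref{lem:trivial} applied to $L_1$,
\[
p^s\can(L)\ge-(k+1)\,p^s\deg H+p^{s-1}(p-1)\deg\Lc.\qedhere
\]
\end{proof}

\section{Degenerations and the canonical volume}\label{sec:deg}

In this section we pass from the canonical degree of a residue field to the canonical volume in characteristic zero. In residue characteristic zero one would use Nakayama's semicontinuity of plurigenera \cite[Chapter VI]{Nak}. For curves in any characteristic, the corresponding step is the specialization of the genus \cite[\S3]{CCJS}. We give a direct proof of the statement that we need.

\begin{proposition}\label{prop:specialize}
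Let $F$ be a smooth projective geometrically integral variety of dimension $k\ge1$ over a field $\Kc$ of characteristic zero. Let $v$ be a discrete valuation of $\Kc(F)$ that has a uniformizer in $\Kc$. Suppose that the residue field extension $L/K$ of $\Kc(F)/\Kc$ is finitely generated of transcendence degree $k$. Let $c\ge0$, and suppose that
\[
\can(L)\ge c\,V^{(k-1)/k}
\]
for every polarization of $L/K$, where $V$ is its volume. Then $K_F$ is pseudoeffective and $\vol(F)\ge c^k$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction preserves dimensions.} For a finite-dimensional $\Kc$-subspace $U\subset\Kc(F)$, let $\overline U\subset L$ be the image of $U\cap\Oc_v$. We show that $\dim_K\overline U=\dim_\Kc U$.

Consider the map from $\widehat\Kc\otimes_\Kc\Kc(F)$ to the completion of $\Kc(F)$. Its source is a domain, because $F$ is geometrically integral. Let $x_1,\dots,x_k\in\Oc_v$ lift a transcendence basis of $L/K$. Their images are algebraically independent over $\widehat\Kc$, so the map is injective on the polynomial ring $\widehat\Kc[x_1,\dots,x_k]$. The source is algebraic over this subring, so the whole map is injective. Thus $v$ defines a norm on $\widehat\Kc\otimes U$ with values in the value group of $\widehat\Kc$. Since $\widehat\Kc$ is complete and discretely valued, this norm has an orthonormal basis. As $U$ is dense in $\widehat\Kc\otimes U$, the assertion follows.

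\emph{Step 2: an intersection inequality.} We show that on every smooth projective birational model $F'$ of $F$, every nef $\QQ$-divisor $A$ satisfies
\begin{equation}\label{eq:nef}
K_{F'}\cdot A^{k-1}\ge c\,(A^k)^{(k-1)/k}.
\end{equation}
By homogeneity and continuity we may take $A$ very ample and effective. Put $U_t=\overline{H^0(F',tA)}\subset L$. Then $1\in U_t$ and $U_tU_{t'}\subset U_{t+t'}$. By Step 1 and Riemann--Roch,
\begin{equation}\label{eq:RR}
\dim_KU_t=\frac{A^k\,t^k}{k!}-\frac{(K_{F'}\cdot A^{k-1})\,t^{k-1}}{2\,(k-1)!}+o(t^{k-1}).
\end{equation}

Every unit of $\Oc_v$ is a ratio of two elements of some $H^0(F',tA)$, and after rescaling by a power of the uniformizer both are units. Hence $U_{t_0}$ generates $L$ over $K$ for some $t_0$. Put $t_j=t_0\,j!$, and define $M_j$ by letting $\Oc(t_jM_j)$ be the lattice generated by $U_{t_j}$. The $M_j$ form an increasing sequence of effective, big, semiample divisors.

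The map defined by $U_{t_j}$ is birational. So the span of the $l$-fold products of elements of $U_{t_j}$ has dimension $M_j^k(lt_j)^k/k!+o(l^k)$. This span lies in $U_{lt_j}$, so $M_j^k\le A^k$. Thus the $M_j$ form a polarization of volume $V\le A^k$.

If $u\in U_t$ and $t$ divides $t_j$, then $u^{t_j/t}\in U_{t_j}$. Therefore $U_t\subset H^0(t)$. Comparing \eqref{eq:RR} with Lemma~\ref{lem:leading} gives $V=A^k$. Then \eqref{eq:RR} gives $\can(L)\le K_{F'}\cdot A^{k-1}$, and \eqref{eq:nef} follows from the hypothesis.

\emph{Step 3: the volume.} Fix an ample Cartier divisor $H$ on $F$. The function $\phi(\epsilon)=\vol(K_F+\epsilon H)^{1/k}$ is continuous, and it is positive for large $\epsilon$. Let $\epsilon>0$ be rational with $\phi(\epsilon)>0$, and apply Lemma~\ref{lem:zariski} to $\epsilon H$. By \eqref{eq:nef} and \eqref{eq:KT},
\[
\phi(\epsilon)^k=(K_{F'}+\epsilon\,\sigma^*H)\cdot P^{k-1}\ge(c+\epsilon)\,\phi(\epsilon)^{k-1}.
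\]
So $\phi(\epsilon)\ge c+\epsilon$ for all such $\epsilon$. By continuity, $\phi$ does not vanish on $(0,\infty)$, and $\phi(0)\ge c$.
\end{proof}

\section{Lower bounds for the fibers of hypersurfaces}\label{sec:hyp}

In this section we prove Theorem~\ref{thm:main}. Our degeneration is a version, with many inseparable variables and nonconstant coefficients, of the construction of Mori \cite{Mor} used by Koll\'ar \cite{Kol}.

\begin{construction}\label{con:W}
Let $p\ge5$ be a prime, $N$ a positive multiple of $p$, and $\FF=\overline\FF_p$. Choose $\delta\in\{1,2\}$ and an integer $3\le r\le n$. Put $m=n+1-r$ and $e=d-\delta N$, and assume
\begin{equation}\label{eq:conditions}
\binom r2\ge n,\qquad e\ge2,\qquad e+\delta m\ge n+2 .
\end{equation}
Let $g_1,\dots,g_m\in\FF[x_0,\dots,x_{n+1}]$ be forms of degree $\delta$ that define a smooth complete intersection $Z$. It has dimension $r$, and $K_Z=(\delta m-n-2)h$, where $h$ is the hyperplane class.

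Let $\Pi\to Z$ be the projective bundle of rank one quotients of $\Oc(\delta)\oplus\Oc^{m}$, with tautological class $\xi$. It has dimension $n+1$, and $\xi$ is globally generated. Its fiber coordinates are $v_0\in H^0(\xi-\delta h)$ and $v_1,\dots,v_m\in H^0(\xi)$. Choose general forms $a_0$ of degree $d$ and $a_1,\dots,a_m$ of degree $e$, and put
\[
G=a_0v_0^N+a_1v_1^N+\dots+a_mv_m^N\in H^0(\Pi,N\xi+eh).
\]
Let $W$ be an irreducible component of $\{G=0\}$. It is not the divisor $\{v_0=0\}$, and we number the coordinates so that $x_0$ does not vanish on $W$.
\end{construction}

For local computations, we trivialize $h$ on $Z$ and $\xi$ on $\Pi$, and we choose \'etale coordinates $z_1,\dots,z_r$ on $Z$. Put
\[
G_l=\sum_i\frac{\partial a_i}{\partial z_l}\,v_i^N,\qquad G_{ll'}=\sum_i\frac{\partial^2a_i}{\partial z_l\partial z_{l'}}\,v_i^N .
\]
Since $p$ divides $N$, we have $dG=\sum_lG_l\,dz_l$ and $dG_l=\sum_{l'}G_{ll'}\,dz_{l'}$.

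\begin{lemma}\label{lem:jets}
At every point of $\Pi$ where $G$ and all the $G_l$ vanish, the matrix $(G_{ll'})$ has rank at least $3$. In particular $dG\ne0$ at the generic point of $W$.
\end{lemma}

\begin{proof}
Fix a closed point of $\Pi$. Some $v_i$ is nonzero there, and forms of degree at least $2$ generate the $2$-jets on $Z$. So the linear map that sends $(a_0,\dots,a_m)$ to the value of $(G,(G_l),(G_{ll'}))$ is surjective onto the space of $2$-jets. The jets with $G=G_l=0$ and Hessian of rank at most $2$ have codimension
\[
1+r+\binom{r-1}2=\binom r2+2>\dim\Pi .
\]
General forms $a_i$ therefore avoid them at every point. If all the $G_l$ vanished along the prime divisor $W$, then the $dG_l$ would be proportional at its generic point, and the rank there would be at most $1$.
\end{proof}

The line bundle $\Lc$ in the next proof is the analogue of Koll\'ar's line bundle of differential forms \cite{Kol}.

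\begin{proposition}\label{prop:W}
Let $L$ be a finite separable extension of $\FF(W)$. Let $\FF\subset K\subset L$ be any subfield over which $L$ has transcendence degree $k\ge1$, and suppose that $c:=N-N/p-k-1\ge0$. Then every polarization of $L/K$, of volume $V$, satisfies
\[
\can(L)\ge c\,V^{(k-1)/k}.
\]
\end{proposition}

\begin{proof}
Let $L'\subset L$ be generated by $L^p$ and the $x_i/x_0$. By Lemma~\ref{lem:jets} and separability, $\Omega_L=(\Omega_\Pi\otimes L)/L\,dG$. As $dG$ lies in $\Omega_Z\otimes L$, we get
\[
E:=L\cdot dL'=(\Omega_Z\otimes L)/L\,dG,
\]
which has dimension $r-1$. Wedge product with $dG$ identifies $\bigwedge^{r-1}E$ with the generic fiber of the pullback of $\Oc(K_Z+N\xi+eh)$.

Choose a model $S$ of $L/K$ with a morphism to $W$ on which the ideal $(G_1,\dots,G_r)\subset\Oc_W$ becomes invertible. Let $\Lc\subset\bigwedge^{r-1}E$ be the pullback of $\Oc(K_Z+N\xi+eh)$ to $S$. Concretely, a form $\eta$ generates $\Lc$ at $x\in S$ exactly when $dG\wedge\eta$ is a unit multiple of $dz_1\wedge\dots\wedge dz_r$.

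We check the local hypothesis of Proposition~\ref{prop:cover} at $x$. We may assume that $G_1$ generates $(G_1,\dots,G_r)\Oc_{S,x}$. If $G_1$ is a unit, then $dz_2\wedge\dots\wedge dz_r$ generates $\Lc_x$. Otherwise Lemma~\ref{lem:jets} applies at the image of $x$. Put $u_l=G_l/G_1\in L'\cap\Oc_{S,x}$, and define elements of $\Omega_Z\otimes\Oc_{S,x}$ by
\[
\theta=\sum_lu_l\,dz_l,\qquad\theta_l=dG_l-u_l\,dG_1\quad(2\le l\le r).
\]
Then $dG=G_1\theta$, and the class of $\theta_l$ in $E$ is $G_1\,du_l$. Modulo the maximal ideal of $x$, the form $\theta$ is nonzero because $u_1=1$. The $dG_l$ span a space of dimension at least $3$ there, so the $\theta_l$ span a space of dimension at least $2$. Hence for some $l$, the forms $\theta$ and $\theta_l$ extend to a basis of $\Omega_Z\otimes\Oc_{S,x}$ by suitable $dz_{i_3},\dots,dz_{i_r}$. Now
\[
dG\wedge du_l\wedge dz_{i_3}\wedge\dots\wedge dz_{i_r}=\theta\wedge\theta_l\wedge dz_{i_3}\wedge\dots\wedge dz_{i_r},
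\]
so $du_l\wedge dz_{i_3}\wedge\dots\wedge dz_{i_r}$ generates $\Lc_x$, as required.

Next we check that $\xi$ is separating on $L_1=(L')^{1/p}=L\big((x_i/x_0)^{1/p}\big)$. On a model of $L_1$, it has the sections
\[
v_1,\ \dots,\ v_m,\qquad v_0x_0^\delta\,(x_i/x_0)^{1/p}\quad(0\le i\le n+1).
\]
The latter are regular because their $p$-th powers are regular and the model is normal. The ratios of these sections generate $\FF(W)\big((x_i/x_0)^{1/p}\big)$, over which $L_1$ is finite and separable.

Finally, $\Lc$ has class $N\xi+(e+\delta m-n-2)h$, so $\deg\Lc\ge N\deg\xi$ by \eqref{eq:conditions}. Proposition~\ref{prop:cover} gives $\can(L)\ge c\deg\xi$. The Cartier divisor $\xi$ is nef on $S$, and it is big because the ratios of its sections generate $\FF(W)$. We conclude by \eqref{eq:KT2}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$ and dimension $n\ge3$. Let $p\ge5$ be a prime, and let $N\le\mu(n,d)$ be a positive multiple of $p$. Let $Y\dra X$ be a dominant, generically finite rational map of degree prime to $p$. Let $Y\dra B$ be a rational fibration whose generic fiber $F$ has dimension $k$. If
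\[
c:=N-\frac Np-k-1\ge0,
\]
then $K_F$ is pseudoeffective and $\vol(F)\ge c^k$.
\end{theorem}

\begin{proof}
We first choose $\delta$ and $r$ satisfying \eqref{eq:conditions}. Let $r_0$ be the least positive integer with $\binom{r_0}2\ge n$. Then $3\le r_0\le n$ and $r_0\le\sqrt{2n}+2$. The choice $\delta=1$, $r=r_0$ works whenever $d-N\ge r_0+1$. This holds if $N\le d-\sqrt{2n}-3$. It also holds if $N\le d/2-1$ and $n\le10$, since then $d-N\ge N+2\ge7$ and $r_0\le5$. In the remaining case, $N\le d/2-1$ and $n\ge11$, and we take $\delta=2$ and $r=\lfloor n/2\rfloor+1$.

Let $R$ be the ring of Witt vectors of $\FF$. Lift the forms $g_i$ and $a_i$ of Construction~\ref{con:W} to $R$. As $R$ is uncountable, we can choose the lift of $a_0$ so that the coefficients of
\begin{equation}\label{eq:X}
p^Na_0+a_1g_1^N+\dots+a_mg_m^N
\end{equation}
are algebraically independent over $\QQ$. There is then a field isomorphism $\CC\cong\overline{\Frac R}$ that carries an equation of $X$ to \eqref{eq:X}. Under this isomorphism, the varieties $Y$ and $B$ and the two rational maps are defined over a finite extension $\Kc_0$ of $\Frac R$. Let $R_0$ be its valuation ring and $\pi$ a uniformizer. The residue field of $R_0$ is $\FF$.

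Set $x_0=1$, and consider the affine $R_0$-scheme with coordinates $x_1,\dots,x_{n+1},v_1,\dots,v_m$ and equations
\[
g_i=pv_i\quad(1\le i\le m),\qquad a_0+a_1v_1^N+\dots+a_mv_m^N=0 .
\]
Its generic fiber is an open subset of $X$. Its special fiber is the open subset $\{x_0v_0\ne0\}$ of $\{G=0\}$. By Lemma~\ref{lem:jets} and the Jacobian criterion, it is smooth over $R_0$ at the generic point of $W$. The local ring there is a discrete valuation ring of $\Kc_0(X)$ with uniformizer $\pi$ and residue field $\FF(W)$. This remains true if $\Kc_0$ is enlarged.

The degree of $\Kc_0(Y)/\Kc_0(X)$ is the sum, over the extensions of this valuation, of the ramification index times the residue degree. So for some extension both numbers are prime to $p$. Let $e_0$ be its ramification index, and replace $\Kc_0$ by $\Kc_0(\pi^{1/e_0})$. By Abhyankar's lemma \cite[Tag 0BRM]{Stacks}, we obtain a discrete valuation $v$ of $\Kc_0(Y)$ that has a uniformizer in $\Kc_0$ and whose residue field $L$ is finite and separable over $\FF(W)$.

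Put $\Kc=\Kc_0(B)$, so that $\Kc(F)=\Kc_0(Y)$. Let $K$ be the residue field of $v$ on $\Kc$. Transcendence degrees cannot increase on passing to residue fields, so $\operatorname{trdeg}(K/\FF)\le n-k$ and $\operatorname{trdeg}(L/K)\le k$. Their sum is $n$, so both are equalities. The theorem now follows from Propositions~\ref{prop:W} and~\ref{prop:specialize}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The inequalities $1\le k\le p-3$ force $p\ge5$. Apply Theorem~\ref{thm:main} with $Y=X$ and $N=p$, so that $c=p-k-2>0$.
\end{proof}

\section{Explicit bounds and covering families}\label{sec:explicit}

Taking $p$ of size $\sqrt\mu$ in Theorem~\ref{thm:main} gives a bound that involves only $n$ and $d$.

\begin{corollary}\label{cor:explicit}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d\ge3$ and dimension $n\ge3$. Every rational fibration of $X$ with fibers of dimension $1\le k\le\mu-3\sqrt\mu$ has fibers of general type.
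\end{corollary}

\begin{proof}
The hypothesis forces $\mu>9$. By Bertrand's postulate there is a prime $p$ with $\sqrt\mu<p\le2\sqrt\mu$, and then $5\le p\le\mu$. Take $N=p\lfloor\mu/p\rfloor$, so that $\mu-p<N\le\mu$. In Theorem~\ref{thm:main} we have
\[
c>\Big(1-\frac1p\Big)(\mu-p)-k-1=\mu-p-\frac\mu p-k\ge\mu-\frac52\sqrt\mu-k>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The lower bound is Corollary~\ref{cor:explicit}. For the upper bound, project $X$ from a general linear space of dimension $d-2$. The general fiber is a smooth hypersurface of degree $d$ in $\PP^{d-1}$. It has dimension $d-2$ and trivial canonical bundle.
\end{proof}

Koll\'ar \cite{Kol} used his degenerations to show that the degree of a uniruling is divisible by certain primes. Theorem~\ref{thm:main} gives such a statement for all families of small dimension whose members are not of general type.

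\begin{corollary}\label{cor:covering}
Let $X\subset\PP^{n+1}_\CC$ be a very general hypersurface of degree $d$ and dimension $n\ge3$. Let $Y\dra B$ be a rational fibration in $k$-dimensional varieties that are not of general type. Then the degree of any dominant, generically finite rational map $Y\dra X$ is divisible by every prime $p$ with $k+3\le p\le\mu$.
\end{corollary}

\begin{proof}
Otherwise Theorem~\ref{thm:main} applies with $N=p$ and $c=p-k-2>0$.
\end{proof}

For instance, Voisin \cite{Voi} showed that a very general Calabi--Yau hypersurface is not swept out by abelian varieties of dimension at least two, leaving open the case of elliptic curves. Corollary~\ref{cor:covering} does not decide that case. It shows that an $(n-1)$-dimensional covering family of elliptic curves, if one exists, has degree divisible by every prime between $5$ and $n-\sqrt{2n}-1$.

\begin{thebibliography}{BCHM}

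\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BBPZ]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[Che]{Che} I.~Cheltsov, \emph{Log pairs on hypersurfaces of degree $N$ in $\PP^N$}, Math. Notes \textbf{68} (2000).

\bibitem[CCJS]{CCJS} N.~Chen, B.~Church, L.~Ji and D.~Stapleton, \emph{The fibering genus of Fano hypersurfaces}, arXiv:2308.12401.

\bibitem[CS]{CS} N.~Chen and D.~Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma \textbf{8} (2020), e24.

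\bibitem[Cut]{Cut} S.~D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. \textbf{264} (2014), 55--113.

\bibitem[dF]{dF} T.~de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. \textbf{192} (2013), 533--566; erratum, \textbf{203} (2016).

\bibitem[Eke]{Eke} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, in Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2, Amer. Math. Soc., 1987.

\bibitem[Fia]{Fia} E.~Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[Hot]{Hot} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[KK]{KK} K.~Kaveh and A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012), 925--978.

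\bibitem[Kho]{Kho} A.~Khovanskii, \emph{Newton polyhedron, Hilbert polynomial, and sums of finite sets}, Funct. Anal. Appl. \textbf{26} (1992), 276--281.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[Mor]{Mor} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[Nak]{Nak} N.~Nakayama, \emph{Zariski-decomposition and Abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Puk]{Puk} A.~Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two}, Math. Ann. \textbf{366} (2016), 721--782.

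\bibitem[Sch]{Sch} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Siu]{Siu} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002, 223--277.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tate]{Tate} J.~Tate, \emph{Genus change in inseparable extensions of function fields}, Proc. Amer. Math. Soc. \textbf{3} (1952), 400--406.

\bibitem[Voi]{Voi} C.~Voisin, \emph{A geometric application of Nori's connectivity theorem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 637--656.

\end{thebibliography}

\end{document}
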